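# Quadratic Julia sets of positive area in every quasisymmetric metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_\theta(z)=e^{2\pi i\theta}z+z^2$. We prove that there are irrational numbers $\theta$, of both Cremer and Siegel type, for which the Julia set of $P_\theta$ has positive measure with respect to every doubling measure on the plane. Every quasisymmetric image of such a Julia set has positive two-dimensional Hausdorff measure, so its conformal dimension is two. This strengthens the theorems of Buff and Chéritat on Cremer and Siegel Julia sets of positive area.

The main step is a count of the orbits entering a perturbed Siegel disk, which applies to all doubling measures at once. We also show that any planar continuum charged by all doubling measures is minimal for conformal dimension.

## 1. Introduction

### 1.1. Fat sets and definitions

The problem of the area of polynomial Julia sets goes back to Fatou. Area depends on the Euclidean metric, whereas much of the geometry of a Julia set is studied only up to quasisymmetry. We recall two notions of size that are invariant in this sense. General background can be found in [Hei01].

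Let $D(x,\rho)$ denote the open Euclidean disk with center $x$ and radius $\rho$. A nonzero locally finite Borel measure $\nu$ on $\mathbb C$ is *$C$-doubling* if
$$\nu(D(x,2\rho))\le C\,\nu(D(x,\rho))\qquad\text{for all }x\in\mathbb C,\ \rho>0 .$$
It is *doubling* if this holds for some $C$. Such a measure may be carried by a set of arbitrarily small Hausdorff dimension.

**Definition (Fat sets).** A Borel set $E\subset\mathbb C$ is *fat* if $\nu(E)>0$ for every doubling measure $\nu$ on $\mathbb C$.

A homeomorphism $f:E\to (Y,d)$ onto a metric space is *quasisymmetric* if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
$$\frac{d(f(x),f(y))}{d(f(x),f(z))}\le\eta\Big(\frac{|x-y|}{|x-z|}\Big)$$
for all distinct $x,y,z\in E$.

**Definition (Conformal dimension, [Pan89]).** The *conformal dimension* of $E$ is the infimum of the Hausdorff dimensions of all quasisymmetric images of $E$.

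We write $\mathcal H^2$ for two-dimensional Hausdorff measure.

### 1.2. History and results

For irrational $\theta$, let $J_\theta$ and $K_\theta$ be the Julia set and the filled Julia set of
$$P_\theta(z):=e^{2\pi i\theta}z+z^2 .$$
Let $r(\theta)$ be the conformal radius at $0$ of the Siegel disk $\Delta_\theta$, with $r(\theta)=0$ when $0$ is a Cremer point.

The set $J_\theta$ has zero area when $\theta$ is of bounded type [Pet96], and for almost every $\theta$ [PZ04]. Shishikura found quadratic Julia sets of Hausdorff dimension two [Shi98]. Buff and Chéritat constructed quadratic Julia sets of positive area, with a Cremer point, with a Siegel disk, or with infinitely many satellite renormalizations [BC12]. Locally connected examples were obtained by Avila and Lyubich [AL22] and by Dudko and Lyubich [DL23]. Qiao and Qu have studied further classes of rotation numbers giving positive area [QQ21], [QQ26].

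These results give no information on conformal dimension. A quasisymmetric map of a square can send a set of positive area to an $\mathcal H^2$-null set [Rom19], and the conformal dimension of Lebesgue measure itself is zero [QW26].

The known computations for polynomials point to small values. Building on work of Carrasco Piaggio [Car14], Kinneberg proved that connected boundaries of John domains have conformal dimension one [Kin17]. By [CJY94], this covers all semi-hyperbolic polynomials with connected Julia sets. For hyperbolic rational maps, Park characterized the postcritically finite ones of Ahlfors-regular conformal dimension one [Par22], while Haïssinsky and Pilgrim obtained values arbitrarily close to two [HP12].

**Question.** Is there a polynomial whose Julia set has positive area in every quasisymmetrically equivalent metric? Is there at least one whose Julia set has conformal dimension greater than one?

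We have not found an answer to either part in the literature. Let $\mathcal S_N$ be the set of irrational numbers $[a_0;a_1,a_2,\dots]$ such that the sequence $(a_k)$ is bounded and $a_k\ge N$ for all $k\ge1$. Our main result answers both parts.

**Theorem A.** *There is an integer $N\ge1$ with the following property. Let $\alpha\in\mathcal S_N$ and $0\le s<r(\alpha)$. Then there are irrational numbers $\theta$ arbitrarily close to $\alpha$ such that $r(\theta)=s$ and:*

*(a) the Julia set $J_\theta$ is fat;*

*(b) every quasisymmetric image $Y$ of $J_\theta$ satisfies $\mathcal H^2(Y)>0$.*

*In particular, $J_\theta$ has conformal dimension two.*

The choice $s=0$ gives Cremer polynomials, and $s>0$ gives Siegel polynomials. Applying (a) to Lebesgue measure recovers the first two theorems of [BC12]. Since (a) and (b) are quasiconformally invariant, they persist under renormalization.

**Corollary 1.1.** *The parameters $c$ for which the Julia set of $z^2+c$ satisfies (a) and (b) are dense in the boundary of the Mandelbrot set. Polynomials whose Julia sets satisfy (a) and (b) exist in every degree $d\ge2$.*

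### 1.3. Counting entrances and dominated measures

Buff and Chéritat perturb a bounded type Siegel polynomial infinitely many times, losing little area of the filled Julia set at each step. They use three tools: the shape of the perturbed Siegel disk, the control of the postcritical set coming from Inou–Shishikura theory, and McMullen's Lebesgue density theorem at Siegel boundaries [McM98]. We keep their scheme and quote the first two tools from their paper. The density estimates are specific to Lebesgue measure and have to be replaced.

As in their argument, an escaping orbit must cross many belts around the Siegel disk. A related use of traps at many scales appears in [AL22]. We attach to each belt a small set near the critical point, and consider the orbits that pass through this set just before being trapped. These sets of orbits are pairwise disjoint. Two covering arguments show that each has measure at least a fixed multiple of the measure of the escaping set. Hence $p$ belts give a loss of order $1/p$, for all $C$-doubling measures simultaneously.

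Part (b) then follows from a statement that involves no dynamics.

**Theorem B.** *Let $E\subset\mathbb C$ be a fat continuum and let $f:E\to Y$ be a quasisymmetric homeomorphism onto a metric space. Then $\mathcal H^2(Y)>0$.*

Fat sets on the line were studied by Staples and Ward [SW98], and minimality of thick Cantor sets by Hakobyan [Hak10]. Ojala, Rajala and Suomala observed that a fat set has positive $q$-dimensional measure in every Ahlfors $q$-regular quasisymmetric image of the ambient space [ORS12, Proposition 1.2]. In Theorem B the map is defined only on $E$, and the image need not be regular.

### 1.4. Organization of the paper

In §2, we prove two elementary lemmas on doubling measures, construct a doubling measure below a given weight, and deduce Theorem B.

In §3, we locate preimages of a bounded type Siegel disk near its boundary and describe the perturbed Siegel disks.

In §4, we estimate the set of orbits lost in one perturbation. We then prove Theorem A and Corollary 1.1.

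## 2. Doubling measures and quasisymmetric images

This section contains the measure theory used in the paper and the proof of Theorem B. We write $a\lesssim b$ if $a/b$ is bounded above, and $a\asymp b$ if also $b\lesssim a$.

### 2.1. Covering and compactness

**Definition (Comparable disks).** Let $X,Z\subset\mathbb C$ be bounded Borel sets and $0<\lambda<1$. We write $X\prec_\lambda Z$ if for every $x\in X$ there is $\rho>0$ such that $D(x,\rho)\cap Z$ contains a disk of radius $\lambda\rho$.

**Lemma 2.1.** *If $X\prec_\lambda Z$ and $\nu$ is $C$-doubling, then $\nu(X)\le C'\nu(Z)$, where $C'$ depends only on $C$ and $\lambda$.*

*Proof.* The radii in the definition are bounded because $Z$ is bounded. By the $5r$-covering lemma, there are disjoint disks $D(x_j,\rho_j)$ of this kind such that the disks $D(x_j,5\rho_j)$ cover $X$. Let $D_j\subset D(x_j,\rho_j)\cap Z$ have radius $\lambda\rho_j$. Enlarging $D_j$ by the factor $6/\lambda$ gives a disk containing $D(x_j,5\rho_j)$. Hence $\nu(X)\le C'\sum_j\nu(D_j)\le C'\nu(Z)$. ∎

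A compact set $X$ is *porous* if, for some $\lambda>0$, every disk $D(x,\rho)$ with $x\in X$ and $\rho\le1$ contains a disk of radius $\lambda\rho$ that misses $X$. In this case
$$X\prec_\lambda\{z:0<\operatorname{dist}(z,X)<\delta\}\qquad\text{for every }\delta>0 .$$
Letting $\delta\to0$ in Lemma 2.1 shows that porous compact sets are null for all doubling measures.

Let $\mathcal M_C$ consist of the zero measure and the $C$-doubling measures with $\nu(D(0,3))\le1$. For a Borel set $X$, put
$$\|X\|_C:=\sup\{\nu(X):\nu\in\mathcal M_C\}.$$

**Lemma 2.2.** *If $X_1\supset X_2\supset\cdots$ are compact, then $\|X_k\|_C\to\|\bigcap_jX_j\|_C$.*

*Proof.* Choose $\nu_k\in\mathcal M_C$ with $\nu_k(X_k)\ge\|X_k\|_C-1/k$. By the doubling condition these measures are locally uniformly bounded. Passing to a subsequence, we assume that they converge vaguely to a measure $\nu$. Then $\nu(D(0,3))\le1$, and for $\rho'<\rho$,
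$$\nu(D(x,2\rho'))\le C\limsup_k\nu_k\big(\overline{D(x,\rho')}\big)\le C\,\nu(D(x,\rho)).$$
Thus $\nu\in\mathcal M_C$. For each $j$ we have $\nu(X_j)\ge\limsup_k\nu_k(X_j)\ge\lim_k\|X_k\|_C$. Letting $j\to\infty$ gives one inequality, and the other is obvious. ∎

### 2.2. A doubling measure below a weight

Let $S=[0,1]^2$. Let $\mathcal D_k$ be the family of its closed dyadic subsquares of side $2^{-k}$, and let $\ell(Q)$ denote the side of $Q$. Two distinct squares of $\mathcal D_k$ are *neighbors*, written $Q\sim Q'$, if they intersect. The parent of $Q$ is denoted by $\widehat Q$.

The next proof is a variant of the mass transfer of Vol'berg and Konyagin [VK87]. The transfers use Metropolis weights, so that an upper bound is preserved.

**Lemma 2.3.** *Let $w$ be a positive function on the dyadic subsquares of $S$ and let $L\ge1$. Suppose that:*

*(W1) $L^{-1}\le w(Q)/w(Q')\le L$ whenever $Q\sim Q'$ or $Q'=\widehat Q$;*

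*(W2) $w(Q)$ is at most the sum of $w$ over the four children of $Q$.*

*Then there is a doubling measure $\nu$ on $\mathbb C$ such that $\nu(Q\cap\operatorname{int}S)\lesssim w(Q)$ for every dyadic $Q\subset S$.*

*Proof.* **Step 1** (Splitting and exchanging). Put $\epsilon=1/(128L)$. We define $u_k:\mathcal D_k\to(0,1]$ inductively, starting from $u_0=1$, and give $Q\in\mathcal D_k$ the mass $m_k(Q)=u_k(Q)w(Q)$.

For $Q\in\mathcal D_{k+1}$, first set
$$v(Q):=u_k(\widehat Q)\,\frac{w(\widehat Q)}{\sum_{\widehat{Q'}=\widehat Q}w(Q')}.$$
This splits the mass of each parent among its children, the child $Q$ receiving $v(Q)w(Q)$. By (W1) and (W2),
$$\frac{u_k(\widehat Q)}{4L}\le v(Q)\le u_k(\widehat Q).\tag{2.1}$$
Next let each $Q$ send the mass $\epsilon\min\{w(Q),w(Q')\}\,v(Q)$ to each neighbor $Q'$. The result is
$$u_{k+1}(Q):=v(Q)+\epsilon\sum_{Q'\sim Q}\frac{\min\{w(Q),w(Q')\}}{w(Q)}\big(v(Q')-v(Q)\big).\tag{2.2}$$
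This is a convex combination. The coefficient of $v(Q)$ is at least $1/2$, and that of each neighbor lies in $[\epsilon/L,\epsilon]$. In particular $0<u_{k+1}\le1$. The total mass is unchanged.

**Step 2** (Comparison of neighbors). Let $\Lambda=256L^2$. We claim that $u_k(Q)\le\Lambda u_k(Q')$ whenever $Q\sim Q'$. Assume this for $k$, and let $Q\sim Q'$ in $\mathcal D_{k+1}$.

If $Q''\sim Q$, then the parents of $Q''$ and $Q'$ coincide or are neighbors. By (2.1) and (2.2),
$$v(Q'')\le\Lambda u_k(\widehat{Q'})\le4L\Lambda\, v(Q')\le8L\Lambda\, u_{k+1}(Q').$$
Formula (2.2) for $Q'$ also gives $v(Q)\le(L/\epsilon)u_{k+1}(Q')$. Since $Q$ has at most eight neighbors,
$$u_{k+1}(Q)\le\big(L/\epsilon+64\epsilon L\Lambda\big)u_{k+1}(Q')=\Lambda u_{k+1}(Q').$$
This proves the claim. Together with (W1), it shows that neighbors have comparable masses.

**Step 3** (The limit). Place the mass $m_k(Q)$ at the center of $Q$. From generation $k$ to generation $k+1$, mass moves by at most $\frac34 2^{-k}$ in the maximum norm. Hence these measures converge to a measure $\nu_0$ on $S$, obtained from generation $k$ by moving mass at most $\frac32 2^{-k}$. Therefore, for $Q\in\mathcal D_k$,
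$$m_k(Q)\le\nu_0(3Q),\qquad \nu_0(Q)\le\sum_{Q'\in\mathcal D_k,\ Q'\subset5Q}m_k(Q')\lesssim m_k(Q)\le w(Q),$$
where $3Q$ and $5Q$ are the concentric enlargements.

Let $x\in S$ and $\rho\le3$. Choose $Q\in\mathcal D_k$ containing $x$ with $\rho/6\le\ell(Q)<\rho/3$. Then $3Q\subset D(x,\rho)$. The set $S\cap D(x,2\rho)$ is covered by boundedly many squares of $\mathcal D_k$, each joined to $Q$ by a bounded chain of neighbors. Thus
$$\nu_0(D(x,2\rho))\lesssim m_k(Q)\le\nu_0(D(x,\rho)).$$

Finally, tile the plane by repeatedly reflecting $S$ in its sides, and let $\nu$ be the sum of the reflected copies of $\nu_0$. For $\rho\le2$ we have $\nu(D(x,\rho))\asymp\nu_0(D(x^*,\rho))$, where $x^*\in S$ is the folded image of $x$. For $\rho\ge1$ we have $\nu(D(x,\rho))\asymp\rho^2$. So $\nu$ is doubling, and it agrees with $\nu_0$ in the interior of $S$. ∎

### 2.3. Proof of Theorem B

To define a weight, we extend the distance of $Y$ from $E$ to $S$. Extensions that are quasisymmetric metrics were constructed by Haïssinsky [Haï09]. A cruder substitute is enough here.

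*Proof of Theorem B.* After a similarity, we assume that $E\subset\operatorname{int}S$.

**Step 1** (Extending the distance). For $x\in E$ and $t\ge0$, let
$$\omega(x,t):=\operatorname{diam}f\big(\{y\in E:|y-x|\le t\}\big).$$
By quasisymmetry,
$$d(f(x),f(y))\asymp\omega(x,|x-y|)\qquad\text{for distinct }x,y\in E.\tag{2.3}$$
Since $E$ is connected, every $t\le\frac12\operatorname{diam}E$ is the distance from $x$ to some point of $E$. Using quasisymmetry again, for each fixed $K$ and all $x,x'\in E$ we obtain
$$\omega(x',t')\lesssim\omega(x,t)\qquad\text{whenever }|x-x'|+t'\le Kt.\tag{2.4}$$
For $t>\frac12\operatorname{diam}E$ this holds because $\omega(x,t)\asymp\operatorname{diam}Y$.

For $x\in S$, let $\delta(x)=\operatorname{dist}(x,E)$, and let $\pi(x)\in E$ be a Borel choice of a nearest point. Define the Borel function
$$\varrho(x,y):=d\big(f(\pi x),f(\pi y)\big)+\omega(\pi x,\delta(x))+\omega(\pi y,\delta(y)).$$
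It satisfies the triangle inequality. We claim that for $x\ne y$,
$$\varrho(x,y)\asymp\omega(\pi x,t),\qquad\text{where }t=\delta(x)+|x-y|.\tag{2.5}$$
Indeed, $\delta(y)\le t$ and $|\pi x-\pi y|\le2t$, so the upper bound follows from (2.4). Conversely, $t\le2\delta(x)+\delta(y)+|\pi x-\pi y|$. Hence one of $\delta(x)$, $\delta(y)$, $|\pi x-\pi y|$ is at least $t/4$. By (2.3) and (2.4), the corresponding term of $\varrho$ is $\gtrsim\omega(\pi x,t)$.

**Step 2** (The weight). For a dyadic square $Q=[a,a+\ell]\times I$, put
$$w(Q):=\int_I\varrho(a+iy,\ a+\ell+iy)\,dy.$$
The triangle inequality gives (W2). By (2.4) and (2.5),
$$w(Q)\asymp\ell(Q)\,\omega\big(\pi x,\delta(x)+\ell(Q)\big)\qquad\text{for every }x\in Q,$$
which gives (W1). Lemma 2.3 provides a doubling measure $\nu$ such that
$$\nu(Q\cap E)\lesssim\ell(Q)\,\omega(x,\ell(Q))\qquad\text{for every }x\in Q\cap E.\tag{2.6}$$

**Step 3** (The lower bound). Let $\{Y_j\}$ be a countable cover of $Y$ by nonempty open sets, and put $X_j=f^{-1}(Y_j)$. Each $X_j$ has positive diameter. Cover it by the dyadic squares that meet it and whose side lies in $(\frac12\operatorname{diam}X_j,\operatorname{diam}X_j]$. There are at most nine of them.

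If $Q$ is one of these squares and $x\in Q\cap X_j$, then some $y\in X_j$ has $|x-y|\ge\ell(Q)/3$. By (2.3), (2.4) and (2.6),
$$\nu(Q\cap E)\lesssim\ell(Q)\operatorname{diam}Y_j .$$
Among all the squares so chosen, keep the maximal ones. They cover $E$ and have disjoint interiors, so $\sum\ell(Q)^2\le1$. The Cauchy–Schwarz inequality yields
$$\nu(E)\lesssim\Big(\sum_j(\operatorname{diam}Y_j)^2\Big)^{1/2},$$
with a constant independent of the cover. Since $E$ is fat, $\mathcal H^2(Y)\gtrsim\nu(E)^2>0$. ∎

## 3. Siegel disks and their perturbations

In this section we prepare the dynamical estimates. For every real $\theta$,
$$K_\theta\subset\overline{D(0,2)}\qquad\text{and}\qquad P_\theta^{-1}(D(0,3))\subset D(0,3).\tag{3.1}$$
A quadratic polynomial has at most one non-repelling cycle in $\mathbb C$, and it has no wandering domains (see [DH85], [Mil06]). So for irrational $\theta$, every bounded Fatou component is eventually mapped onto $\Delta_\theta$, and $K_\theta=J_\theta$ if $r(\theta)=0$.

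### 3.1. Preimages near the boundary

Fix $\alpha$ of bounded type. Write $P=P_\alpha$ and $\Delta=\Delta_\alpha$, and let $c=-e^{2\pi i\alpha}/2$ be the critical point. We use two known results.

- The boundary $\partial\Delta$ is a quasicircle containing $c$ (Douady, Ghys, Herman and Świątek; see [Dou87], [Świ98]).
- The Julia set $J_\alpha$ is porous [McM98, §4]. By §2.1, it is null for every doubling measure.

The other component of $P^{-1}(\Delta)$ is $U:=\{2c-z:z\in\Delta\}$. It is a quasidisk disjoint from $\overline\Delta$, with $c\in\partial U$. Let $\Omega:=\widehat{\mathbb C}\setminus\overline\Delta$, and let $B(z,R)$ denote the disk of radius $R$ about $z$ in the hyperbolic metric of $\Omega$.

The next lemma is a form of McMullen's principle of nearby critical points [McM98]. We include the proof because we need to know where the disk is sent.

**Lemma 3.1.** *There is $R>1$ with the following property. For every $\varepsilon>0$ and every $z\in\Omega$ close enough to $\partial\Delta$, the disk $B(z,R)$ contains a closed hyperbolic disk of radius $1/R$ that is mapped into $U\cap D(c,\varepsilon)$ by an iterate of $P$.*

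*Proof.* Extend the linearizing map of $\Delta$ to a $K$-quasiconformal map $\Phi:\mathbb C\to\mathbb C$ such that
$$\Phi(\Delta)=\mathbb D,\qquad\Phi(c)=1,\qquad\Phi\circ P=e^{2\pi i\alpha}\Phi\ \text{ on }\overline\Delta.$$
Since $\alpha$ is of bounded type, there is $\kappa\in(0,1)$ with two properties. First, $|e^{2\pi ij\alpha}-1|\ge\kappa/j$ for all $j\ge1$. Second, for $0<t<1$, every point of $\partial\mathbb D$ lies within distance $t$ of $e^{-2\pi im\alpha}$ for some $0\le m\le1/(\kappa t)$.

Put $\zeta=\Phi(z)$, $t=|\zeta|-1$ and $\tau=\kappa^2t$. Choose $m$ as above for the point $\zeta/|\zeta|$. The critical values of $P^m$ are the points $P^j(c)$ with $1\le j\le m$, and none of them lies in $\Phi^{-1}(D(1,\tau))$. Let $g$ be the univalent branch of $P^{-m}$ on this domain with $g(c)\in\partial\Delta$.

The map $G=\Phi\circ g\circ\Phi^{-1}$ is $K^2$-quasiconformal on $D(1,\tau)$. By uniqueness of lifts, it equals the rotation by $e^{-2\pi im\alpha}$ on $D(1,\tau)\cap\overline{\mathbb D}$.

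On $D(1,\tau/2)$ the map $G$ is quasisymmetric, with distortion depending only on $K$ [Hei01, Theorem 11.14]. It preserves the distance between $1$ and $1-\tau/4$. Consequently $G(D(1,\tau/2))$ has diameter $\lesssim t$, and the image of any subdisk of radius $\gtrsim t$ contains a disk of radius $\gtrsim t$.

Since $\Phi(U)$ is a quasidisk with $1$ on its boundary, $\Phi(U)\cap D(1,\tau/2)$ contains a disk of radius $\gtrsim t$. Its image under $G$ contains a disk $D_*$ of radius $\asymp t$, at distance $\lesssim t$ from $\zeta$. The disk $D_*$ misses $\overline{\mathbb D}$, because $\overline\Delta$ is forward invariant and disjoint from $U$. Thus, in the hyperbolic metric of $\widehat{\mathbb C}\setminus\overline{\mathbb D}$, the concentric half of $D_*$ contains a disk of definite radius at bounded distance from $\zeta$.

The map $\Phi:\Omega\to\widehat{\mathbb C}\setminus\overline{\mathbb D}$ and its inverse are uniformly continuous for the hyperbolic metrics. This gives the required disk in $\Omega$, with $R$ depending only on $\alpha$. Its image under $P^m$ lies in $U\cap\Phi^{-1}(D(1,\tau))$, and this set shrinks to $c$ as $t\to0$. ∎

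### 3.2. Perturbed Siegel disks

If $r(\theta)>0$, let $\varphi_\theta:D(0,r(\theta))\to\Delta_\theta$ be the linearizing map with $\varphi_\theta(0)=0$ and $\varphi_\theta'(0)=1$. The following semicontinuity is standard.

**Lemma 3.2.** *Let $\theta_j\to\theta$, all irrational, with $\liminf r(\theta_j)\ge t>0$. Then $r(\theta)\ge t$, and $\varphi_{\theta_j}\to\varphi_\theta$ locally uniformly in $D(0,t)$.*

*Proof.* The maps $\varphi_{\theta_j}$ are normalized and univalent, so they form a normal family on every smaller disk. Any limit is a normalized univalent linearization of $P_\theta$. Its power series is unique because $\theta$ is irrational. ∎

Let $\alpha=[a_0;a_1,a_2,\dots]\in\mathcal S_N$ have convergents $p_n/q_n$. For a number $A>1$, define
$$\alpha_n:=\big[a_0;a_1,\dots,a_n,\lfloor A^{q_n}\rfloor,N,N,\dots\big],\qquad P_n:=P_{\alpha_n},\qquad e_n:=\alpha_n-\frac{p_n}{q_n}.\tag{3.2}$$
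Then $\alpha_n\in\mathcal S_N$ for large $n$, $\alpha_n\to\alpha$, and $|e_n|^{1/q_n}\to1/A$. For $0<\rho<1$, put
$$X_n(\rho):=\Big\{\zeta\in\mathbb C:\ \Big|\frac{\zeta^{q_n}}{\zeta^{q_n}-e_n}\Big|<\frac{\rho^{q_n}}{\rho^{q_n}+|e_n|}\Big\}.$$
Let $T_n$ be the Siegel disk of the restriction of $P_n$ to $\Delta$. It is an open subset of $\Delta\cap\Delta_{\alpha_n}$ satisfying $P_n(T_n)\subset T_n$.

We quote Propositions 4, 5, 7 and 11 of [BC12], in the numbering of the arXiv version. The growth condition $\limsup(\log A_n)^{1/q_n}\le1$ required there holds for $A_n=\lfloor A^{q_n}\rfloor$.

**Lemma 3.3 (Buff–Chéritat).** *There is $N\ge1$ such that for every $\alpha\in\mathcal S_N$ and $A>1$ there are holomorphic maps $\chi_n:D(0,q_n^{-3/q_n})\to\mathbb C$, with $\chi_n(0)=0$, having the following properties.*

*(a) If $n$ is large and $\zeta^{q_n}=e_n$, then $\chi_n(\zeta)$ is a nonzero periodic point of $P_n$.*

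*(b) We have $|\chi_n'(0)|\to r(\alpha)$, and $\chi_n(z/\chi_n'(0))\to\varphi_\alpha(z)$ locally uniformly in $D(0,r(\alpha))$.*

*(c) For each $\rho<1$, we have $\chi_n(X_n(\rho))\subset T_n$ for all large $n$.*

*(d) For each $\delta>0$, the postcritical set of $P_n$ lies in the $\delta$-neighborhood of $\Delta$ for all large $n$.*

We fix this $N$ from now on. By (b), we may pass to a subsequence, still indexed by $n$, along which $\chi_n$ converges locally uniformly in $\mathbb D$ to an isomorphism $\chi:\mathbb D\to\Delta$.

To describe $X_n(\rho)$, write $q=q_n$, $u=\zeta^q/e_n$ and $\Lambda=\rho^q/|e_n|$. Then
$$\zeta\in X_n(\rho)\iff(\Lambda+1)|u|<\Lambda|u-1|.\tag{3.3}$$

The first consequence is known (compare [ABC04]).

**Lemma 3.4.** *We have $r(\alpha_n)\to r(\alpha)/A$.*

*Proof.* Take $\rho\in(1/A,1)$. For large $n$ we have $\Lambda\ge1$, so (3.3) holds whenever $|u|<1/3$. Hence for each $t<1/A$ and all large $n$, the Siegel disk $\Delta_{\alpha_n}$ contains $\chi_n(D(0,t))$, and $\chi_n$ is univalent on $D(0,t)$. This gives $\liminf r(\alpha_n)\ge r(\alpha)/A$.

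Suppose that $r(\alpha_n)\ge t>r(\alpha)/A$ along a subsequence. By Lemma 3.2, these Siegel disks eventually contain a fixed neighborhood of the curve $\chi(\{|\zeta|=1/A\})$. By Lemma 3.3(a), they then contain nonzero periodic points, which is impossible. ∎

The second consequence is that $P_n^{-1}(T_n)$ contains disks of definite relative size near every point of a compact part of $U$.

**Lemma 3.5.** *Let $H'\Subset H\Subset U\setminus P^{-1}(0)$ be open sets. For all large $n$ and every $y\in H'$, there is $t>0$ such that $D(y,2t)\subset H$ and $D(y,t)\cap P_n^{-1}(T_n)$ contains a disk of radius $t/10$.*

*Proof.* If $\operatorname{Re}u\le-|u|/2$, then $|u-1|>|u|+1/2$. In that case (3.3) holds as soon as $|u|\le\Lambda/2$. Thus $X_n(\rho)$ contains the set
$$\big\{\zeta:\ 0<|\zeta|<2^{-1/q}\rho,\ \ |\arg(-\zeta^q/e_n)|<\pi/3\big\}.$$
This is a union of $q$ equally spaced sectors, each of opening $2\pi/(3q)$.

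On a neighborhood of $\overline H$, the maps $\psi_n=\chi_n^{-1}\circ P_n$ are defined and univalent for large $n$, and they converge to $\chi^{-1}\circ P$. Choose $0<\rho_0<\rho_1<\rho<1$ such that $\rho_0\le|\psi_n|\le\rho_1$ on $H$ for large $n$.

Let $x=\psi_n(y)$. Rotating $x$ by an angle at most $\pi/q$, we reach a point $x'$ on the axis of one of the sectors. For large $n$,
$$D\big(x',|x|/(2q)\big)\subset X_n(\rho)\cap D\big(x,4|x|/q\big).$$
The ratio of these two radii is $1/8$. Both radii tend to zero, so the distortion of $\psi_n^{-1}$ on the larger disk tends to one, uniformly in $y\in H'$. Pulling back by $\psi_n$ and applying Lemma 3.3(c) proves the lemma. ∎

## 4. Proof of Theorem A

We first show that one perturbation loses little measure, uniformly over the $C$-doubling measures. Then we repeat the perturbation while letting $C$ tend to infinity.

### 4.1. Orbits leaving the Siegel disk

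We keep the notation of §3, with $\alpha\in\mathcal S_N$ and $A>1$ fixed. Let
$$V_\delta:=\{z:\operatorname{dist}(z,\Delta)<\delta\}.$$
Let $Y_n(\delta)$ be the set of points whose orbit under $P_n$ visits $\overline\Delta$ and, at some later time, lies outside $V_\delta$. By (3.1), it is a Borel subset of $D(0,3)$.

**Proposition 4.1.** *For all $\delta>0$ and $C\ge1$, we have $\|Y_n(\delta)\|_C\to0$ as $n\to\infty$.*

*Proof.* Let $R$ be given by Lemma 3.1, and fix an integer $p\ge1$.

**Step 1** (Belts and entrances). We construct compact belts $\Sigma_1,\dots,\Sigma_p\subset\Omega$ and open sets
$$H_k'\Subset H_k\Subset U\setminus P^{-1}(0),\qquad1\le k\le p,$$
such that the sets $H_k$ are pairwise disjoint.

Suppose this has been done for the indices smaller than $k$. Since $c\notin U$, there is $\varepsilon>0$ such that $D(c,\varepsilon)$ misses $P^{-1}(0)$ and the sets $H_j$ already chosen. Take $b_k\in(0,\delta)$ so small that every $z\in\overline{V_{b_k}}\cap\Omega$ satisfies both the conclusion of Lemma 3.1 for $\varepsilon$ and the inclusion $B(z,R+2)\subset D(0,3)$.

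Since $P(\overline\Delta)=\overline\Delta$, there is $d_k\in(0,b_k)$ with $P(\overline{V_{d_k}})\subset V_{b_k}$. Put
$$\Sigma_k:=\overline{V_{b_k}}\setminus V_{d_k}.$$
Cover $\Sigma_k$ by finitely many disks $B(z_j,1)$ with $z_j\in\Sigma_k$. Lemma 3.1 gives closed hyperbolic disks $B_j\subset B(z_j,R)$ of radius $1/R$, and integers $m_j$, such that $P^{m_j}(B_j)\subset U\cap D(c,\varepsilon)$. Choose $H_k'\Subset H_k\Subset U\cap D(c,\varepsilon)$ so that $H_k'$ contains all the compact sets $P^{m_j}(B_j)$.

For all large $n$ and all $1\le k\le p$, the following statements hold.

1. $P_n(V_{d_k})\subset V_{b_k}$.
2. For every $z\in\Sigma_k$, the disk $B(z,R+1)$ contains a hyperbolic disk of radius $1/R$ that is mapped into $H_k'$ by an iterate of $P_n$.
3. The postcritical set of $P_n$ misses $H_k$ and all the disks $B(z,R+2)$ with $z\in\Sigma_k$.
4. The conclusion of Lemma 3.5 holds for $H_k'$ and $H_k$.

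Statements 1 and 2 follow from $P_n\to P$, since only finitely many iterates are involved. Statement 3 follows from Lemma 3.3(d), because all the sets concerned lie in one compact subset of $\Omega$.

Fix such an $n$ and define
$$F_k:=\bigcup_{j\ge0}P_n^{-j}(H_k'),\qquad Z_k:=\bigcup_{j\ge0}P_n^{-j}\big(H_k\cap P_n^{-1}(T_n)\big).$$
By (3.1), these are open subsets of $D(0,3)$.

**Step 2** (The sets $Z_k$ are disjoint). An orbit starting in $Z_k$ visits $H_k$ and lies in $T_n$ from the next moment on. Since $T_n\subset\Delta$ is disjoint from $U$, this orbit has a last point in $U$, and that point belongs to $H_k$. The sets $H_k$ are pairwise disjoint, and hence so are the sets $Z_k$.

**Step 3** (Two comparisons). We claim that there is $\lambda>0$, depending only on $R$, such that
$$Y_n(\delta)\prec_\lambda F_k\qquad\text{and}\qquad F_k\prec_\lambda Z_k\qquad\text{for }1\le k\le p.\tag{4.1}$$

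Let $x\in Y_n(\delta)$. After visiting $\overline\Delta$, the orbit of $x$ leaves $V_{d_k}$. By statement 1, the first point $z=P_n^j(x)$ at which it does so belongs to $\Sigma_k$. By statement 3, the branch $g$ of $P_n^{-j}$ with $g(z)=x$ is univalent on the simply connected domain $B(z,R+2)$.

Let $B'\subset B(z,R+1)$ be the disk from statement 2. Then $g(B')\subset F_k$. Uniformize $\Omega$ by $\mathbb D$, sending $z$ to $0$. In this coordinate $B(z,R+1)\Subset B(z,R+2)$ are round disks depending only on $R$, and $B'$ is a round disk whose radius is bounded below in terms of $R$. By Koebe's distortion theorem, there is $\rho>0$ such that $g(B')\cap D(x,\rho)$ contains a disk of radius $\lambda\rho$, with $\lambda=\lambda(R)$. This proves the first relation.

Now let $x\in F_k$, with $y=P_n^j(x)\in H_k'$. Take $t$ from statement 4. By statement 3, the branch of $P_n^{-j}$ sending $y$ to $x$ is univalent on $D(y,2t)\subset H_k$. The disk $D(y,t)$ contains a disk of radius $t/10$ lying in $H_k\cap P_n^{-1}(T_n)$, and the branch maps this smaller disk into $Z_k$. Koebe's theorem gives the second relation, with an absolute constant.

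**Step 4** (Counting). Let $\nu\in\mathcal M_C$. By (4.1) and two applications of Lemma 2.1,
$$\nu(Y_n(\delta))\le C''\nu(Z_k)\qquad\text{for }1\le k\le p,$$
where $C''$ depends only on $C$ and $R$. Summing over $k$ and using Step 2, we get
$$p\,\nu(Y_n(\delta))\le C''\nu(D(0,3))\le C''.$$
Thus $\limsup_n\|Y_n(\delta)\|_C\le C''/p$. Since $p$ is arbitrary, the proposition follows. ∎

### 4.2. Construction of the rotation number

Fix $s\ge0$. For irrational $\theta$ with $r(\theta)>s$, define
$$W_\theta:=\varphi_\theta\big(\{|z|\le s\}\big),\qquad G_\theta:=\bigcup_{k\ge0}P_\theta^{-k}(\Delta_\theta\setminus W_\theta).$$
Both $W_\theta$ and $\Delta_\theta\setminus W_\theta$ are invariant. So $G_\theta$ is a nonempty open subset of $K_\theta$, and orbits starting in it never meet $W_\theta$.

**Lemma 4.2.** *Let $\alpha\in\mathcal S_N$ and $A>1$ satisfy $r(\alpha)/A>s$. If $E\subset G_\alpha$ is compact, then $\|E\setminus G_{\alpha_n}\|_C\to0$ for every $C\ge1$.*

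*Proof.* Write $W_n=W_{\alpha_n}$. By Lemmas 3.2 and 3.4, this set is defined for large $n$, and $W_n\to W_\alpha$ in the Hausdorff metric. By compactness, there is $k$ with $P^k(E)\subset\Delta\setminus W_\alpha$. Hence $P_n^k(E)\subset\Delta\setminus W_n$ for large $n$.

We have
$$P_n^{-1}(W_n)=W_n\cup W_n',\qquad\text{where }W_n':=\{-e^{2\pi i\alpha_n}-z:z\in W_n\}.$$
The sets $W_n'$ converge to a compact subset of $U$. So there is $\delta>0$ such that $W_n'\cap V_\delta=\emptyset$ for large $n$.

Let $x\in E\setminus Y_n(\delta)$. From time $k$ on, the orbit of $x$ under $P_n$ stays in $V_\delta$. It is outside $W_n$ at time $k$ and never meets $W_n'$ afterwards, so it never enters $W_n$. The orbit is bounded. Therefore either $x\in J_{\alpha_n}$, or the orbit enters $\Delta_{\alpha_n}\setminus W_n$. This shows that
$$E\setminus G_{\alpha_n}\subset Y_n(\delta)\cup J_{\alpha_n}.$$
The set $J_{\alpha_n}$ is null for every doubling measure, since $\alpha_n$ is of bounded type. Proposition 4.1 finishes the proof. ∎

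*Proof of Theorem A.* **Step 1** (The induction). Put $C_j=j+4$. Let $\theta_0=\alpha$, let $I_0$ be any closed interval with $\alpha$ in its interior, and let $E_0$ be a closed disk in $G_\alpha$. We construct numbers $\theta_j$, nested closed intervals $I_j$, and nested compact sets $E_j$, each containing an open disk $D_j$.

Once $D_j$ is chosen, the doubling condition gives $\gamma_j>0$ such that $\nu(D_j)\ge\gamma_j\,\nu(D(0,3))$ for every $C_j$-doubling measure $\nu$. We set
$$\varepsilon_j:=2^{-j-2}\min\{\gamma_0,\dots,\gamma_j\}.$$
The requirements, for all $j\ge0$, are as follows.

- (i) $\theta_j\in\mathcal S_N\cap\operatorname{int}I_j$, $r(\theta_j)>s$, and $E_j\subset G_{\theta_j}$.
- (ii) The interval $I_{j+1}$ has length less than $2^{-j}$ and omits the $j$-th term of a fixed enumeration of $\mathbb Q$. Moreover, $r(\theta)<s+2^{-j}$ for every irrational $\theta\in I_{j+1}$.
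- (iii) $\|E_j\setminus E_{j+1}\|_{C_j}<\varepsilon_j$.

Suppose that stage $j$ has been reached. Choose $A>1$ with
$$s<r(\theta_j)/A<s+2^{-j},$$
and form the sequence (3.2) for $\theta_j$. By Lemmas 3.4 and 4.2, a sufficiently late term $\theta_{j+1}$ belongs to $\mathcal S_N\cap\operatorname{int}I_j$ and satisfies
$$s<r(\theta_{j+1})<s+2^{-j},\qquad\|E_j\setminus G\|_{C_j}<\varepsilon_j,\quad\text{where }G:=G_{\theta_{j+1}}.$$
By Lemma 3.2, any sufficiently small closed interval $I_{j+1}$ centered at $\theta_{j+1}$ satisfies (ii).

The compact sets $\{z\in E_j:\operatorname{dist}(z,\mathbb C\setminus G)\le1/k\}$ decrease to $E_j\setminus G$ as $k\to\infty$. By Lemma 2.2, the set
$$E_{j+1}:=\{z\in E_j:\operatorname{dist}(z,\mathbb C\setminus G)\ge1/k\}$$
satisfies (iii) when $k$ is large.

Lebesgue measure, normalized on $D(0,3)$, belongs to $\mathcal M_{C_j}$ and gives $D_j$ mass at least $\gamma_j>\varepsilon_j$. Hence $D_j$ meets the open set $G$. So $E_{j+1}$ contains a disk $D_{j+1}$ when $k$ is large. This completes the induction.

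**Step 2** (The limit map). By (ii), the numbers $\theta_j$ converge to an irrational number $\theta\in I_0$ with $r(\theta)\le s$. By (i) and Lemma 3.2, $r(\theta)=s$.

Let $E=\bigcap_jE_j$ and $x\in E$. The orbit of $x$ under each $P_{\theta_j}$ lies in $\overline{D(0,2)}$, and therefore $x\in K_\theta$. If $s=0$, then $K_\theta=J_\theta$, so $x\in J_\theta$.

Suppose that $s>0$ and $x\notin J_\theta$. Then $P_\theta^k(x)\in\Delta_\theta=\varphi_\theta(D(0,s))$ for some $k$. By Lemma 3.2, for large $j$,
$$P_{\theta_j}^k(x)\in\varphi_{\theta_j}(D(0,s))\subset W_{\theta_j}.$$
This contradicts $x\in G_{\theta_j}$. Hence $E\subset J_\theta$ in both cases.

**Step 3** (The conclusion). Let $\nu$ be any doubling measure, normalized so that $\nu(D(0,3))=1$. There is $k$ such that $\nu\in\mathcal M_{C_j}$ for all $j\ge k$. By (iii),
$$\nu(J_\theta)\ge\nu(E)\ge\nu(D_k)-\sum_{j\ge k}\varepsilon_j\ge\frac{\gamma_k}{2}>0.$$
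This proves (a). The set $J_\theta$ is a continuum, so (b) follows from Theorem B. ∎

*Proof of Corollary 1.1.* Let $\theta$ be given by Theorem A. Suppose that an iterate of a polynomial $F$ has a quadratic-like restriction hybrid equivalent to $P_\theta$, in the sense of [DH85]. After restriction to a smaller neighborhood of $K_\theta$, the conjugacy extends to a quasiconformal map $h$ of $\mathbb C$. The Julia set of $F$ contains $h(J_\theta)$.

If $\nu$ is doubling, then so is the measure $X\mapsto\nu(h(X))$, because $h$ is quasisymmetric. Thus $h(J_\theta)$ is a fat continuum. By Theorem B, the Julia set of $F$ satisfies (a) and (b).

Small copies of the Mandelbrot set accumulate at every point of its boundary [DH85], [McM00]. Each copy contains a parameter with a renormalization hybrid equivalent to $P_\theta$. This parameter has an indifferent cycle, so it lies in the boundary of the Mandelbrot set. This proves the first assertion.

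For $d\ge3$ and small $\varepsilon\neq0$, the polynomial $P_\theta(z)+\varepsilon z^d$ has a quadratic-like restriction around $0$. The multiplier of an indifferent fixed point is invariant under orientation-preserving conjugacies [Nai83]. By the straightening theorem [DH85], this restriction is hybrid equivalent to $P_\theta$. ∎

**Remark.** The size of $N$ matters only in Lemma 3.3(d). Qu's preprint [Qu24] obtains this control of the postcritical set without the high type assumption. With that result, the same proof allows $N=1$ and gives a dense set of rotation numbers. We have not used it. Our argument does not decide whether the infinitely renormalizable Julia sets of [AL22] and [DL23] are fat.
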